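\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sx}{{\mathsf x}}
\newcommand{\sy}{{\mathsf y}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Elastic scattering from random free surfaces]{Elastic scattering from random free surfaces in three dimensions: absence of Rayleigh waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider elastic waves in a three-dimensional half space with a traction-free rough boundary. A flat boundary carries Rayleigh waves at every frequency. We prove that an arbitrarily small random roughness destroys them. For a class of stationary multiscale random surfaces, the Navier operator almost surely has purely absolutely continuous spectrum, and every wave of finite energy is asymptotic to compressional and shear body waves, so that no energy stays near the surface. At almost every frequency, the scattering of a beam is shown to be uniquely solvable with the angular spectrum representation as the only radiation condition. The proof rests on a mean square bound for beams, on shape derivatives, and on a rigidity property of the elastic energy density at a rough free boundary.
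\end{abstract}

\maketitle

\section{Introduction}

The scattering of elastic waves by unbounded rough surfaces is a basic model in seismology and ultrasonics. Its mathematical theory has been developed mostly for rigid surfaces. In two dimensions we refer to Arens \cite{Arens} for integral equations and to Elschner and Hu \cite{EH12,EH15} for the variational approach, which goes back to Chandler-Wilde and Monk \cite{CM} in acoustics. In three dimensions, Hu, Li and Zhao \cite{HLZ} derived the upward angular spectrum representation (UASR) and proved uniqueness for Lipschitz graphs. Existence and a priori bounds, also for random rigid surfaces, were obtained in \cite{HWXZ}. These results depend on Rellich identities, which show that a rigid graph does not guide waves.

The surface of the Earth, however, is free of traction, and a flat free surface does guide waves. About two thirds of the power of a vertical point load goes into the Rayleigh wave \cite{MP}. As noted in \cite{HLZ}, this is why the results of that paper do not carry over to free surfaces. Locally perturbed free surfaces were treated in \cite{DG,DMN}; see also \cite{Wat} for a scalar impedance analogue. There the Rayleigh waves persist and form a scattering channel of their own. For a surface that is random everywhere, formal perturbation theory predicts that a Rayleigh wave is attenuated \cite{MM}, and transport models describe its conversion into body waves \cite{MBC}. Such approximations do not decide whether the conversion is complete. Part of the energy might travel along the surface forever, or be trapped by Anderson localization.

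The closest rigorous results known to us concern the discrete Laplacian on a half space with a random boundary potential. Jak\v si\'c and Last proved that its spectrum inside the band is almost surely purely absolutely continuous \cite{JL00}, and they excluded surface states there in two dimensions at large or small disorder \cite{JL01}. The splitting into scattering states and surface states goes back to Davies and Simon \cite{DS}. In the lattice model each random variable is a monotone perturbation of rank one. A deformation of a free surface has infinite rank and no sign, because it changes mass and stiffness together.

In this paper we show that the conversion is complete, for a multiscale random roughness of arbitrarily small amplitude in a homogeneous medium. The argument has three parts. First, stationarity implies that an incident beam produces a field which is square integrable along the surface. This is a form of the relation between the mean dwell time and the density of states, familiar in physics \cite{Pie}. Second, we exclude singular spectrum. Spectral averaging in the manner of \cite{SW} needs monotonicity. Instead we show, with the Birman--Solomyak formula \cite{BS}, that the Hadamard shape derivative vanishes on the singular subspace; this step is related to the singular spectral shift of \cite{Aza}. The resulting overdetermined boundary condition cannot hold on a rough surface, by a mechanism akin to the instability of stressed surfaces \cite{AT}. Third, we compare the fields of a beam above two surfaces that differ by one small bump. Their difference is generated by a force on the bump and is again square integrable along the surface. Such forces turn out to be numerous enough to leave no room for a surface channel.

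Section \ref{sec:2} contains the formulation and the main results, and Section \ref{sec:3} the deterministic tools. The three parts of the argument occupy Sections \ref{sec:4}, \ref{sec:5} and \ref{sec:6}. Section \ref{sec:7} lists what remains open.

\section{Problem formulation}\label{sec:2}

For a bounded profile $f$ on $\R^2$ and $x=(x',x_3)$, put
\[
D=\{x_3>f(x')\},\quad \Gamma=\partial D,\quad U_L=\{x_3>L\},\quad S_L=D\setminus\overline U_L .
\]
The medium in $D$ has unit density and Lam\'e constants $\mu>0$, $3\lambda+2\mu>0$. We write $c_{\rm p}^2=\lambda+2\mu$, $c_{\rm s}^2=\mu$ and
\[
\sigma(u)=\lambda(\nabla\cdot u){\rm I}+\mu(\nabla u+\nabla u^\top),\quad \Delta^*u=\nabla\cdot\sigma(u),\quad Tu=\sigma(u)\nu,
\]
where $\nu$ is the outward unit normal. Let $H$ be the self-adjoint operator in $L^2(D)^3$ given by the form
\[
a(u,v)=\int_D\sigma(u):\nabla\bar v\dd x,\qquad u,v\in H^1(D)^3,
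\]
which is closed by Korn's inequality. Thus $H=-\Delta^*$ with the condition $Tu=0$ on $\Gamma$. Its resolvent is $R(z)=(H-z)^{-1}$ and its spectral measure is $P$. The operator $-\Delta^*$ in $\R^3$ is denoted by $H_0$, with resolvent $R_0(z)$. The energy of a time-dependent field in a set $V$ is
$\mathcal E_V(u;t)=\int_V\big(|\partial_tu|^2+\sigma(u):\nabla\bar u\big)\dd x$.

Fix $0<\alpha<1$ and a real $\phi\in C_0^\infty(\R^2)$ with $\int\phi\ne0$. The random profile is
\begin{equation}\label{model}
f=f_0+\sum_{n\ge0}\sum_{k\in\Z^2}2^{-n(1+\alpha)}\eta_{n,k}\,\phi_{n,k},\qquad \phi_{n,k}(x')=\phi(2^nx'-k).
\end{equation}
The $\eta_{n,k}$ are independent and identically distributed. Their law has a density, and its support is compact and contains $0$. The background $f_0$ is independent of them, is bounded in $C^2(\R^2)$ by a constant, and has a law invariant under translations by $\Z^2$. For example, $f_0$ may be zero or periodic, and $\eta_{n,k}$ uniform on $[-\delta,\delta]$ with any $\delta>0$. The series is bounded in $C^{1,\alpha}(\R^2)$. We fix $\Lambda$ such that $\|f\|_{C^{1,\alpha}}\le\Lambda$ for all realizations and for the small deformations of them used below, and set $b=\Lambda+3$.

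\begin{theo}\label{main}
For the surface \eqref{model}, the following holds almost surely.

(i) The spectrum of $H$ is $[0,\infty)$ and is purely absolutely continuous.

(ii) Let $u$ solve $\partial_t^2u+Hu=0$ with initial data in $H^1(D)^3\times L^2(D)^3$. There are solutions $w_\pm$ of $\partial_t^2w=\Delta^*w$ in $\R^3$, with the same total energy as $u$, such that
\[
\lim_{t\to\pm\infty}\mathcal E_D(u-w_\pm;t)=0 .
\]
In particular, $\mathcal E_{S_L}(u;t)\to0$ as $t\to\pm\infty$ for every $L$.
\end{theo}

Assertion (ii) is false for a flat surface, where a packet of Rayleigh waves keeps a fixed share of its energy in a layer.

We turn to time-harmonic waves of frequency $\omega$. Put $E=\omega^2$, $\kappa_{\rm p}=\omega/c_{\rm p}$ and $\kappa_{\rm s}=\omega/c_{\rm s}$. A hat denotes the Fourier transform in $x'$, with dual variable $\xi$. For $z\notin[0,\infty)$ let
\[
\beta=(z/c_{\rm p}^2-|\xi|^2)^{1/2},\qquad \gamma=(z/c_{\rm s}^2-|\xi|^2)^{1/2}
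\]
be the roots with positive imaginary part. For $z=E$ we take their limits from above. A \emph{beam} is a field
\[
u^{\rm in}=\nabla\int_{\R^2}g_{\rm p}(\xi)e^{\ii(\xi\cdot x'-\beta x_3)}\dd\xi+\nabla\times\int_{\R^2}g_{\rm s}(\xi)e^{\ii(\xi\cdot x'-\gamma x_3)}\dd\xi
\]
with $g_{\rm p}\in C_0^\infty(|\xi|<\kappa_{\rm p})$ and $g_{\rm s}\in C_0^\infty(|\xi|<\kappa_{\rm s})^3$. The scattering problem is to find $u$, in $H^1(S_L)^3$ for every $L$, such that
\begin{equation}\label{bvp}
\Delta^*u+\omega^2u=0\ \text{ in }D,\qquad Tu=0\ \text{ on }\Gamma,
\end{equation}
and $v=u-u^{\rm in}$ satisfies the UASR of \cite{HLZ}:
\begin{equation}\label{uasr}
\hat v(\xi,x_3)=A_{\rm p}(\xi)(\xi,\beta)^\top e^{\ii\beta(x_3-b)}+\boldsymbol A_{\rm s}(\xi)e^{\ii\gamma(x_3-b)},\quad (\xi,\gamma)\cdot\boldsymbol A_{\rm s}=0,\quad x_3>b .
\end{equation}

\begin{theo}\label{beam}
For almost every $\omega>0$ and every beam, the problem \eqref{bvp}--\eqref{uasr} almost surely has exactly one solution. It satisfies $\mathbb E\|u\|^2_{H^1(S_L)}<\infty$ for every $L$.
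\end{theo}

\section{Resolvents and local deformations}\label{sec:3}

In this section $f$ is any profile with $\|f\|_{C^{1,\alpha}}\le\Lambda$.

\subsection{Local estimates}
A \emph{box} is a set $K=\{x\in D:|x_1|,|x_2|,x_3<r\}$ with $r>b+3$. We use the following standard facts. Solutions of $\Delta^*u+zu=0$ are real analytic. If $Tu=0$ and $K'$ is a larger box than $K$, then
\begin{equation}\label{cacc}
\|u\|_{H^1(K)}\le C\big(\|u\|_{L^2(K')}+\|\Delta^*u\|_{L^2(K')}\big).
\end{equation}
For balls $B\Subset B'$, $0<\alpha'\le\alpha$ and $p\ge3/(1-\alpha')$, weak solutions obey the Schauder estimate \cite[Chapter 6]{Mor}
\begin{equation}\label{sch}
\|u\|_{C^{1,\alpha'}(B\cap D)}\le C\big(\|u\|_{L^2(B'\cap D)}+\|\Delta^*u\|_{L^p(B'\cap D)}+\|Tu\|_{C^{\alpha'}(B'\cap\Gamma)}\big).
\end{equation}
Using $p=6$ and then $p=\infty$, we see that local traction-free solutions of $\Delta^*u+zu=0$ are $C^{1,\alpha}$ up to $\Gamma$. The same holds for $u\in P(I)L^2$ with $I$ bounded, with local bounds in terms of $\|u\|_{L^2}$. For $z\notin\R$ and small $|c|$, the Combes--Thomas estimate \cite{CT} says that $e^{c|x'|}R(z)e^{-c|x'|}$ is bounded from $(H^1)^*$ to $H^1$. Finally, after flattening $\Gamma$ the resolvent is strongly continuous in $f$ for the topology of $C^1_{\rm loc}$. Hence the spectral projections, their singular parts and the events used below are measurable in $f$; see \cite[Chapter V]{CL}.

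\begin{lemm}\label{sing}
Let $R=R(-1)$. The $n$-th singular value of $R^m:L^2(D)^3\to H^1(K)^3$ is $O(n^{-(m-1)/3})$, and $1_KR$ is a Hilbert--Schmidt operator in $L^2(D)^3$. Both bounds are uniform in $f$.
\end{lemm}

\begin{proof}
The embedding $H^1(K)\subset L^2(K)$ has singular values $O(n^{-1/3})$. Since $HR^m=R^{m-1}-R^m$, the first claim follows from \eqref{cacc} by induction on $m$. The embedding also shows that $1_KR1_{K'}=(1_KR^{1/2})(R^{1/2}1_{K'})$ has singular values $O(n^{-2/3})$. The function $u=R1_{D\setminus K'}v$ solves $\Delta^*u=u$ in $K'$. Two applications of \eqref{cacc} and the embedding give the same bound for $1_KR1_{D\setminus K'}$.
\end{proof}

\subsection{Sources of beams}
Let $\vartheta=\vartheta_1(x')\vartheta_2(x_3)$ with $\hat\vartheta_1\in C_0^\infty(\R^2)$ and $\vartheta_2\in C_0^\infty(b+1,b+2)$. A source $\theta$ is \emph{admissible at $E$} if
\[
\theta=\nabla\vartheta,\ \ \supp\hat\vartheta_1\subset\{|\xi|<\kappa_{\rm p}\},\qquad\text{or}\qquad\theta=\nabla\times(\vartheta e_j),\ \ \supp\hat\vartheta_1\subset\{|\xi|<\kappa_{\rm s}\}.
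\]
In the first case $R_0(z)\theta=\nabla\psi$, where
\begin{equation}\label{free}
\hat\psi(\xi,x_3)=\frac{\ii\,\hat\vartheta_1(\xi)}{2c_{\rm p}^2\beta}\int_\R e^{\ii\beta|x_3-y|}\vartheta_2(y)\dd y,
\end{equation}
and the second case is analogous. From now on $I$ is a compact interval in $(0,\infty)$ with rational endpoints. We fix a sequence $(\theta_l)$ of sources of both types and all $j$, admissible at $\min I$ and normalized in $L^2$, in which $\hat\vartheta_1$ and $\vartheta_2$ run through dense sets up to normalization.

\begin{lemm}\label{detect}
Let $\Delta^*w+zw=0$ in $U_b$.

(i) If $z\ne0$, $e^{c|x'|}w\in L^2(U_b)^3$ for some $c>0$, and $(w,\theta_l)=0$ for all $l$, then $w=0$.

(ii) If $z=E\pm\ii\eps$ with $0<\eps<1$ and $\theta$ is admissible at $E$, then
\[
\sum_{j\in\Z^2}\big|\big(w,\theta(\cdot-(j,0))\big)\big|^2\le C_{\theta,E}\,\eps\,\|w\|^2_{L^2(U_b)} .
\]
\end{lemm}

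\begin{proof}
We use the splitting
\begin{equation}\label{split}
w=-c_{\rm p}^2z^{-1}\nabla\nabla\cdot w+c_{\rm s}^2z^{-1}\nabla\times\nabla\times w .
\end{equation}
(i) For $b+1<x_3<b+2$, the transforms of $\nabla\cdot w$ and $\nabla\times w$ are analytic in $\xi$ and vanish on a disc. So $w$ vanishes in this slab, and hence in $U_b$.

(ii) Let $\theta=\nabla\vartheta$ and $d=\nabla\cdot w$. Then $\|d\|_{L^2(U_{b+1})}\le C\|w\|_{L^2(U_b)}$ and $\hat d(\xi,x_3)=\hat d(\xi,b+1)e^{\ii\beta(x_3-b-1)}$. On $\supp\hat\vartheta_1$ we have $\Im\beta\le C\eps$, so that
\[
\int_{\supp\hat\vartheta_1}|\hat d(\xi,b+1)|^2\dd\xi\le C\eps\|w\|^2_{L^2(U_b)} .
\]
The numbers to be summed are Fourier coefficients of $\hat d(\cdot,b+1)$ times a bounded function supported in $\supp\hat\vartheta_1$. Bessel's inequality gives the claim. For the second type of source use $\nabla\times w$.
\end{proof}

\begin{lemm}\label{up}
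Let $\theta$ be a sum of sources admissible at $E$, and let $z=E+\ii\eps$ with $0<\eps<1$. Suppose that $u\in L^2(D)^3$ solves $-\Delta^*u-zu=\theta$ in $U_{b-1}$. Then $u-R_0(z)\theta$ has the form \eqref{uasr}, and so has $u$ with $b+2$ in place of $b$. The amplitudes, multiplied by any power of $|\xi|$, are bounded in $L^2(\R^2)$ by $C(1+\|u\|_{L^2(S_b)})$, and so is $\|u\|_{L^2(S_L)}$ for each $L$. The constants do not depend on $\eps$ or $f$.
\end{lemm}

\begin{proof}
By \eqref{free}, $R_0(z)\theta$ is bounded in every slab uniformly in $\eps$, and has the required form in $U_{b+2}$. Apply \eqref{split} to $u-R_0(z)\theta$. Its two parts are square integrable solutions of Helmholtz equations in $U_{b-1/2}$. By interior regularity their traces on $x_3=b-1/2$ obey the stated bound in every Sobolev space.
\end{proof}

\subsection{Boundary values of the resolvent}
Given $I$ and $K$, define
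\[
G:H^1(D)^3\to\mathcal X=L^2(K)^3\times L^2(K)^9\times\ell^2,\qquad Gu=\big(u|_K,\nabla u|_K,(2^{-l}(u,\theta_l))_l\big),
\]
and $M(z)=GR(z)G^*$. If $B$ is Hilbert--Schmidt, then $BR(z)B^*$ has nontangential limits in norm at almost every real point; see \cite[Chapter 6]{Yaf} and \cite{Nab}. By Lemma \ref{sing}, $GP([0,n])$ is Hilbert--Schmidt for every $n$. The part of the resolvent on $(n,\infty)$ is holomorphic across $(0,n)$. Therefore $M(z)$ has a nontangential limit $M(E)$ from above, in norm, at almost every $E$. The same is true of $GR(z)QG^*$ for any orthogonal projection $Q$ commuting with $H$. The same splitting shows that $M(z)-M(-1)$ is compact.

We shall also use the Luzin--Privalov theorem \cite{Koo}. A holomorphic function in a half plane, or in a Jordan domain with rectifiable boundary, is zero if it has nontangential limit zero on a set of positive length.

\subsection{Local deformations}
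Let $\phi_*$ be one of the $\phi_{n,k}$. Choose $\zeta_0\in C_0^\infty(-b+1,b-1)$ equal to $1$ on $[-\Lambda-1,\Lambda+1]$, and put $X=\phi_*(x')\zeta_0(x_3)e_3$. For small real $s$, the map $\Phi_s={\rm id}+sX$ takes $D$ onto the domain with profile $f+s\phi_*$. The unitary map $u\mapsto(\det\nabla\Phi_s)^{1/2}u\circ\Phi_s$ turns the Navier operator of that domain into an operator $H_s$ in $L^2(D)^3$. If $K$ is large enough to contain $D\cap\supp X$ away from its top and sides, the form of $H_s$ is
\[
a_s(u,v)=a(u,v)+(q_sGu,Gv),\qquad u,v\in H^1(D)^3 .
\]
Here $q_s$ multiplies the first two components by a matrix function supported in $\supp X$ and annihilates the third. It is self-adjoint for real $s$, and $q_0=0$. There is $s_0>0$, independent of $f$ and $K$, such that $q_s$ is holomorphic in $|s|<2s_0$ with $\|q_s\|\,\|M(-1)\|\le1/2$. Hence $1+q_sM(z)$ is Fredholm of index zero. For real $s$ and $\Im z>0$,
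\begin{equation}\label{res}
R_s(z)=R(z)-R(z)G^*q_sGR_s(z),\qquad GR_s(z)G^*=M(z)(1+q_sM(z))^{-1},
\end{equation}
where $R_s$ is the resolvent of $H_s$. We need Hadamard's formula in the following form. Integrals in ${\rm d}x'$ are taken along $\Gamma$, and $q_s'=\partial_sq_s$.

\begin{lemm}\label{had}
Near $\supp X$, let $u,v$ be $C^1$ up to $\Gamma$, with $Tu=Tv=0$ and $\Delta^*u,\Delta^*v\in L^2$. Put $\mathcal Ju=(X\cdot\nabla)u+\frac12(\nabla\cdot X)u$. Then
\begin{align*}
(q_0'Gu,Gv)&=-\int\phi_*\,\sigma(u):\nabla\bar v\dd x'+(\mathcal Ju,\Delta^*v)+(\Delta^*u,\mathcal Jv),\\
(\mathcal Ju,v)+(u,\mathcal Jv)&=-\int\phi_*\,u\cdot\bar v\dd x' .
\end{align*}
\end{lemm}

\begin{proof}
Differentiating the transformed energy density at $s=0$ gives
\[
\nabla\cdot\big(X\,\sigma(u):\nabla\bar v\big)-\sigma(\bar v):\nabla(\mathcal Ju)-\sigma(u):\nabla(\mathcal J\bar v),
\]
an expression in which the second derivatives cancel. Integrate by parts over $\{x_3>f+\delta\}$, where $u,v$ are in $H^2$, and let $\delta\to0$. The traction terms tend to zero by continuity. The second formula is the divergence theorem.
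\end{proof}

The proof uses only that $X=\phi_*e_3$ near $\Gamma$. So the lemma also computes $q_s'$ for real $s\neq0$, on the domain with profile $f+s\phi_*$ and with the field $X\circ\Phi_s^{-1}$.

\section{Uniqueness and existence for incident beams}\label{sec:4}

This section uses only the uniform bounds on $f$ and the invariance of its law under $\Z^2$. Let $\Omega_j=S_b\cap\{x'\in j+[0,1)^2\}$, and define a measure $\rho$ by $\rho(J)=\mathbb E\tr(1_{\Omega_0}P(J)1_{\Omega_0})$. By Lemma \ref{sing}, $\int(1+E)^{-2}\dd\rho(E)<\infty$. The Poisson integral of $\rho$ thus has finite boundary values almost everywhere. So almost every $E>0$ is \emph{regular}, in the sense that
\begin{equation}\label{reg}
\sup_{0<\eps<1}\mathbb E\big(\eps\|R(E\pm\ii\eps)1_{\Omega_0}\|_{\rm HS}^2\big)=\sup_{0<\eps<1}\int\frac{\eps\dd\rho(E')}{(E'-E)^2+\eps^2}<\infty .
\end{equation}

\begin{lemm}\label{dwell}
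If $E$ is regular and $\theta$ is admissible at $E$, then
\[
\sup_{0<\eps<1}\mathbb E\|R(E+\ii\eps)\theta\|^2_{L^2(S_b)}<\infty .
\]
\end{lemm}

\begin{proof}
Let $z=E+\ii\eps$, let $\theta^j=\theta(\cdot+(j,0))$, and let $(v_m)$ be an orthonormal basis of $L^2(\Omega_0)^3$. By stationarity,
\[
\mathbb E\|R(z)\theta\|^2_{L^2(S_b)}=\sum_j\mathbb E\|R(z)\theta^j\|^2_{L^2(\Omega_0)}=\mathbb E\sum_m\sum_j|(R(\bar z)v_m,\theta^j)|^2 .
\]
By Lemma \ref{detect}(ii), the inner sum is at most $C\eps\|R(\bar z)v_m\|^2$. Now use \eqref{reg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{beam}]
Let $E=\omega^2$ be regular.

Step 1 (existence). Take $\vartheta_2\ge0$ with support so small that $\int e^{\ii\kappa y}\vartheta_2(y)\dd y\neq0$ for $0\le\kappa\le\kappa_{\rm s}$. By \eqref{free} there is a sum $\theta$ of admissible sources with $R_0(E+\ii0)\theta=u^{\rm in}$ for $x_3<b+1$. Put $u_m=R(E+\ii/m)\theta$. By Lemma \ref{dwell} and Fatou's lemma, $\liminf_m\|u_m\|^2_{L^2(S_b)}$ has finite expectation. Choose a subsequence realizing the lower limit. By Lemma \ref{up} and \eqref{cacc} summed over cells, a further subsequence of $u_m-R_0(E+\ii/m)\theta$ converges weakly in every $H^1(S_L)^3$. The limit $v$ satisfies \eqref{uasr}. Then $u=u^{\rm in}+v$ is a solution and obeys the mean square bound.

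Step 2 (uniqueness). Let $u$ be a solution with $u^{\rm in}=0$. Betti's formula in $S_b$ and the flux identity of \cite[Lemma 4.2]{HLZ} give
\[
0=\Im\int_{x_3=b}Tu\cdot\bar u\dd x'=\omega^2\int_{|\xi|<\kappa_{\rm p}}\beta|A_{\rm p}|^2\dd\xi+\mu\int_{|\xi|<\kappa_{\rm s}}\gamma|\boldsymbol A_{\rm s}|^2\dd\xi .
\]
Thus \eqref{uasr} contains only evanescent modes, and $\|u\|^2_{H^1(S_{2m})}=o(m)$ by dominated convergence. Let $\zeta_m(x_3)$ be a smooth cutoff at scale $m$, equal to $1$ below $m$ and to $0$ above $2m$. With $z=E+\ii/m$ we get $\|(H-z)\zeta_mu\|=o(m^{-1/2})$. By \eqref{reg} and Fatou's lemma, almost surely $\|R(\bar z)1_{\Omega_0}\|=O(m^{1/2})$ along a subsequence. Hence $1_{\Omega_0}u=1_{\Omega_0}R(z)(H-z)\zeta_mu$ is zero, and $u=0$ by analyticity.
\end{proof}

Let $\mathcal A$ be the set of profiles such that, for every $I$ and $l$,
\begin{equation}\label{A}
\liminf_{m\to\infty}\|R(E+\ii/m)\theta_l\|_{L^2(S_b)}<\infty\quad\text{for almost every }E\in I .
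\end{equation}
By Lemma \ref{dwell} and the theorems of Fatou and Fubini, $f\in\mathcal A$ almost surely.

\section{Absence of singular spectrum}\label{sec:5}

\subsection{Vanishing of the shape derivative}
The first lemma says that, at almost every energy, no member of a deformation family has a real pole. It holds for every profile.

\begin{lemm}\label{pole}
Fix $f$, $\phi_*$, $I$ and $K$. For almost every $E\in I$, the operator $1+q_sM(E)$ is invertible for all $s\in[-s_0,s_0]$.
\end{lemm}

\begin{proof}
Put $\mathcal L(z,s)=1+q_sM(z)$, and let $F(z):\mathcal X\to\ell^2$ be the third component of $M(z)$.

Step 1. There is $\delta>0$ such that, for complex $z$ and $s$ within distance $\delta$ of $I$ and $[-s_0,s_0]$, the equation $a_s(u,\cdot)=z(u,\cdot)$ has no nonzero solution supported in $\overline K$. Otherwise, coercivity and Rellich's compactness theorem would give such a solution with real $z$ and $s$. This would be a solution of the Navier equation in the deformed domain with bounded support, contrary to analyticity.

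Step 2. For such $z,s$ with $\Im z>0$, $F(z)$ is injective on $\ker\mathcal L(z,s)$. Indeed, let $\mathcal L\sx=0$ and $F\sx=0$, and put $u=R(z)G^*\sx$. Then $\sx=-q_sGu$, so $a_s(u,\cdot)=z(u,\cdot)$. The Combes--Thomas estimate and Lemma \ref{detect}(i) give $u=0$ in $U_b$. By analyticity $u=0$ outside $K$. Step 1 gives $u=0$, and so $\sx=0$.

Step 3. For real $s$ and $E\in I$, $F(E)$ vanishes on $\ker\mathcal L(E,s)$. Indeed, if $\sx=-q_sM(E)\sx$, then $(M(E)\sx,\sx)$ is real. Hence
\[
\eps\|R(E+\ii\eps)G^*\sx\|^2=\Im(M(E+\ii\eps)\sx,\sx)\to0 .
\]
Since $G^*\sx$ is supported below $b$, Lemma \ref{detect}(ii) gives $F(E)\sx=0$.

Step 4. Suppose that, for $E$ in a set of positive outer measure, $M(E)$ exists and $\mathcal L(E,s_E)$ is not invertible for some $s_E\in[-s_0,s_0]$. Since $\mathcal L(E,0)=1$, the analytic Fredholm theorem shows that $s_E$ is isolated. So there are a finite rank operator $\Pi$, a closed disc $\Delta$ with $s_E$ in its interior, and an integer $n$, such that on the triangle $|\Re z-E|\le\Im z\le1/n$
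\[
\|M(z)\|\le n,\qquad\|(\mathcal L+\Pi)^{-1}\|\le n\ \ (s\in\Delta),\qquad\|\mathcal L^{-1}\|\le n\ \ (s\in\partial\Delta).
\]
We take the disc and the triangle so small that Step 2 applies. The data $\Pi,\Delta,n$ can be chosen from countable families. Hence the same data serve for all $E$ in a set $Z$ of positive outer measure and diameter less than $1/n$. The set $\mathcal O=\{{\rm dist}(\Re z,Z)<\Im z<1/n\}$ is a Lipschitz Jordan domain.

For a finite rank operator $V:\ell^2\to\mathcal X$, put
\[
d_V(z,s)=\det\big(1+(VF(z)-\Pi)(\mathcal L(z,s)+\Pi)^{-1}\big).
\]
This function is bounded and holomorphic on $\mathcal O\times\Delta$. It vanishes exactly where $\mathcal L+VF$ is not invertible. The function $d_0(z,\cdot)$ has no zero on $\partial\Delta$, so the number of its zeros $s_j(z)$ in $\Delta$, counted with multiplicity, is constant. The resultant
\[
r(z)=\prod_jd_V(z,s_j(z))
\]
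is therefore bounded and holomorphic in $\mathcal O$.

Fix $z_0\in\mathcal O$. By Step 2, for each $j$ there is $V_j$ such that $V_jF$ maps the kernel of $\mathcal L(z_0,s_j(z_0))$ isomorphically onto a complement of its range, and $V_j$ takes its values in that complement. Then $d_{V_j}(z_0,s_j(z_0))\ne0$. A generic linear combination $V$ of the $V_j$ gives $r(z_0)\ne0$.

On the other hand, let $z\to E\in Z$ inside the triangle. By Hurwitz's theorem one of the $s_j(z)$ tends to $s_E$, and $d_V(E,s_E)=0$ by Step 3. So $r(z)\to0$. The Luzin--Privalov theorem gives $r\equiv0$, a contradiction.
\end{proof}

Let $P^{\rm sing}$ be the singular part of $P$, and let $(v_i)$ be a real orthonormal basis of $\mathfrak h=P^{\rm sing}(I)L^2(D)^3$. Put $\Psi=(v_i)_i$ and $\Xi=(H^{1/2}v_i)_i$. The bounds following \eqref{sch} hold uniformly on the unit ball of $\mathfrak h$. Hence $\Psi$, $\Xi$ and $\Delta^*\Psi$ are $\ell^2$-valued fields of class $C^{1,\alpha}_{\rm loc}(\overline D)$. Products of such fields will include the scalar product of $\ell^2$. Define the continuous function
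\[
h_f=\sigma(\Psi):\nabla\Psi-|\Xi|^2\quad\text{on }\Gamma .
\]

\begin{lemm}\label{hzero}
For the surface \eqref{model}, almost surely $h_f\equiv0$.
\end{lemm}

\begin{proof}
First fix $f$ and $\phi_*$, and let $P_s$ be the spectral measure of $H_s$. Let $N\subset I$ be a Borel null set containing the exceptional sets of Lemma \ref{pole} for an exhausting sequence of boxes. By \eqref{res}, $(R_s(E+\ii\eps)g,g)$ has a finite limit for all $E\in I\setminus N$, all $s\in[-s_0,s_0]$ and all $g\in L^2$ of bounded support. A singular measure is carried by the set where its Poisson integral tends to infinity. Hence
\[
P_s^{\rm sing}(I)=P_s(N)\quad\text{for every }s\in[-s_0,s_0].
\]

Put $\mathsf B_s=R_s(-1)^9$. Its derivative is
\[
\mathsf B_s'=-\sum_{j=1}^9R_s(-1)^jG^*q_s'GR_s(-1)^{10-j}.
\]
One exponent in each term is at least $5$, so $\mathsf B_s'$ is bounded in trace norm by Lemma \ref{sing}. For $s_1<s_2$ and every polynomial $p$,
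\[
\int_{s_1}^{s_2}\tr\big(\mathsf B_s'\,p'(\mathsf B_s)\big)\dd s=\tr\big(p(\mathsf B_{s_2})-p(\mathsf B_{s_1})\big)=\int_0^1p'(y)\varsigma(y)\dd y .
\]
The last equality is Krein's trace formula, with $\varsigma\in L^1$ independent of $p$ \cite[Chapter 8]{Yaf}. So the signed measure $\int_{s_1}^{s_2}\tr(\mathsf B_s'1_{(\cdot)}(\mathsf B_s))\dd s$ is absolutely continuous; this is the formula of \cite{BS}. In particular,
\[
\int_{s_1}^{s_2}\tr\big(\mathsf B_s'P_s(N\cap J)\big)\dd s=0
\]
for all $s_1<s_2$ and all intervals $J$. Taking $J$ with rational endpoints, we find that for almost every $s$ the measure
\[
\tr\big(\mathsf B_s'P_s({\rm d}E)\big)=-9(1+E)^{-10}\tr\big(q_s'GP_s({\rm d}E)G^*\big)
\]
vanishes on $N$. Therefore $\tr(q_s'GP_s^{\rm sing}(I)G^*)=0$ for almost every $s$.

We evaluate this trace on the deformed domain by Lemma \ref{had}. The compression of $\mathcal J$ to $\mathfrak h$ is of trace class, by Lemma \ref{sing}. By cyclicity,
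\[
2\sum_i(\mathcal Jv_i,Hv_i)=2\sum_i(\mathcal JH^{1/2}v_i,H^{1/2}v_i)=-\int\phi_*|\Xi|^2\dd x' .
\]
So the trace equals $-\int\phi_*h_{f+s\phi_*}\dd x'$.

Now condition on all variables in \eqref{model} except $\eta_{n,k}$, and cover the range of its coefficient by intervals of length $s_0$. Since $\eta_{n,k}$ has a density, $\int\phi_{n,k}h_f\dd x'=0$ almost surely. This holds for all $n,k$ simultaneously. As $\int\phi\ne0$ and $h_f$ is continuous, $h_f=0$.
\end{proof}

\subsection{Rigidity at a rough free boundary}
Fix $\eta_*\ne0$ in the support of the law of $\eta_{n,k}$. We call $f$ \emph{rough} if for every $x_0'\in\R^2$ there are $y_m\to x_0'$ and $r_m\to0$ such that
\begin{equation}\label{blow}
g_m(Y')=\frac{f(y_m+r_mY')-f(y_m)-r_m\nabla f(y_m)\cdot Y'}{r_m^{1+\alpha}}
\end{equation}
converges in $C^1_{\rm loc}(\R^2)$ to $\eta_*\phi$ plus an affine function.

\begin{lemm}\label{rough}
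The profile \eqref{model} is almost surely rough.
\end{lemm}

\begin{proof}
Given $m$ and $\delta>0$, call $(n,k)$ with $n\ge m$ good if the following holds: $|\eta_{n,k}-\eta_*|<\delta$, and $|\eta_{n',k'}|<\delta$ for all other $(n',k')$ with $|n'-n|\le m$ for which $\supp\phi_{n',k'}$ meets the disc of radius $m2^{-n}$ about $2^{-n}k$. This event involves a bounded number of variables, so its probability has a positive lower bound depending only on $m,\delta$. Events whose levels differ by more than $2m$ are independent. Hence, almost surely, for all $m$ and rational $\delta$, every disc contains points $2^{-n}k$ with $(n,k)$ good and $n$ arbitrarily large.

Take a good pair and consider $r^{-1-\alpha}f(y+rY')$ with $y=2^{-n}k$ and $r=2^{-n}$. The levels below $n-m$, together with $f_0$, have second derivatives $O(2^{-m(1-\alpha)})$. The levels above $n+m$ have $C^1$ norm $O(2^{-m\alpha})$. The remaining levels differ from $\eta_*\phi$ by at most $C_m\delta$ in $C^1(|Y'|\le m)$. Let $m\to\infty$ with $C_m\delta\to0$.
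\end{proof}

\begin{lemm}\label{rigid}
Let $f$ be rough. Let $\Psi\in C^{1,\alpha}_{\rm loc}(\overline D)$ be a real $\ell^2$-valued field with $\Delta^*\Psi$ locally bounded and $T\Psi=0$. If $\sigma(\Psi):\nabla\Psi$ is locally Lipschitz on $\Gamma$, then $\sigma(\Psi)=0$ on $\Gamma$.
\end{lemm}

\begin{proof}
Fix $x_0\in\Gamma$, take $y_m,r_m$ as in \eqref{blow}, and let $x_m=(y_m,f(y_m))$. Put $\sigma_m=\sigma(\Psi)(x_m)$, $\sigma_0=\sigma(\Psi)(x_0)$, $p=\nabla f(x_0')$ and
\[
\Psi_m(Y)=r_m^{-1-\alpha}\big[\Psi(x_m+r_mY)-\Psi(x_m)-r_m\nabla\Psi(x_m)Y\big].
\]
The domains $(D-x_m)/r_m$ converge to the half space $\mathbb H=\{Y_3>p\cdot Y'\}$. For $|Y|\le1/r_m$, the $\alpha$-H\"older seminorms of $\nabla\Psi_m$ are bounded and $|\nabla\Psi_m|\le C|Y|^\alpha$. Also $\Delta^*\Psi_m=O(r_m^{1-\alpha})$ on bounded sets. On the boundary we insert
\[
\sigma(\Psi)=\sigma_m+r_m^\alpha\sigma(\Psi_m),\qquad\nabla f=\nabla f(y_m)+r_m^\alpha\nabla g_m .
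\]
On bounded sets, the traction condition and the Lipschitz condition become
\[
\sigma(\Psi_m)(-\nabla f(y_m),1)^\top=\sigma_m(\nabla g_m,0)^\top+O(r_m^\alpha),\qquad\sigma_m:\nabla\Psi_m=O(r_m^\alpha+r_m^{1-\alpha}).
\]
Project $\Psi_m$ onto the finite-dimensional subspace of $\ell^2$ spanned by the entries of $\sigma_0$. By the Arzel\`a--Ascoli theorem a subsequence converges in $C^1_{\rm loc}$ to a field $\mathcal Z$ with $\Delta^*\mathcal Z=0$ and $|\nabla\mathcal Z|\le C|Y|^\alpha$ in $\mathbb H$. With $\mathbf n=(-p,1)^\top$,
\[
\sigma(\mathcal Z)\mathbf n=\eta_*\sigma_0(\nabla\phi,0)^\top+{\rm const},\qquad\sigma_0:\nabla\mathcal Z=0\qquad\text{on }\partial\mathbb H .
\]

Let $\mathcal Z_0$ be the Boussinesq--Cerruti solution of $\Delta^*\mathcal Z_0=0$ in $\mathbb H$ with $\sigma(\mathcal Z_0)\mathbf n=\eta_*\sigma_0(\nabla\phi,0)^\top$. It is smooth up to the boundary and has finite energy, and its gradient tends to zero at infinity. After subtraction of a linear field, $\mathcal Z-\mathcal Z_0$ is a traction-free solution. Boundary regularity on half balls of radius $r\to\infty$ bounds its second derivatives by $Cr^{\alpha-1}$. So $\mathcal Z-\mathcal Z_0$ is affine. Then $\sigma_0:\nabla\mathcal Z_0$ is constant on $\partial\mathbb H$, and the constant is zero by the decay at infinity.

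Since $\sigma_0\mathbf n=0$, we have $\sigma_0:\nabla\mathcal Z_0=\sum_{j=1}^2\sigma_0e_j\cdot(\partial_j+p_j\partial_3)\mathcal Z_0$, which involves only tangential derivatives. Betti's formula and an integration by parts along $\partial\mathbb H$ give
\[
\int_{\mathbb H}\sigma(\mathcal Z_0):\nabla\mathcal Z_0\dd Y=-\eta_*\int_{\partial\mathbb H}\sigma_0(\nabla\phi,0)^\top\cdot\mathcal Z_0\dd Y'=\eta_*\int_{\partial\mathbb H}\phi\,\sigma_0:\nabla\mathcal Z_0\dd Y'=0 .
\]
Thus $\sigma(\mathcal Z_0)=0$, and so $\sigma_0(\nabla\phi,0)^\top\equiv0$. The values of $\nabla\phi$ span $\R^2$, because $\phi\neq0$ has compact support. Together with $\sigma_0\mathbf n=0$ this gives $\sigma_0=0$.
\end{proof}

\begin{theo}\label{nosing}
For the surface \eqref{model}, almost surely $H$ has no singular spectrum.
\end{theo}

\begin{proof}
Fix $I$. By Lemma \ref{hzero}, $\sigma(\Psi):\nabla\Psi=|\Xi|^2$ on $\Gamma$, and the right hand side is locally Lipschitz. Lemmas \ref{rough} and \ref{rigid} give $\sigma(\Psi)=0$, and hence $\Xi=0$, on $\Gamma$. Since $H^{1/2}$ is invertible on $\mathfrak h$, every $u\in\mathfrak h$ has vanishing trace as well as vanishing traction. Its extension $\tilde u$ by zero therefore satisfies $H_0\tilde u=\widetilde{Hu}$. Iterating, we get $\|H_0^j\tilde u\|\le(\max I)^j\|u\|$ for all $j$. So the Fourier transform of $\tilde u$ has compact support, and $\tilde u$ is analytic. It vanishes below $\Gamma$, whence $\mathfrak h=0$. Countably many $I$ cover $(0,\infty)$. Finally, $0$ is not an eigenvalue, since no nonzero rigid motion is square integrable.
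\end{proof}

\section{Absence of Rayleigh waves}\label{sec:6}

\subsection{The wave operator}
Let $A=H^{1/2}$ and $A_0=H_0^{1/2}$. Let $L^2_+$ consist of the fields in $L^2(\R^3)^3$ whose full Fourier transform is supported in $\xi_3\ge0$. Let $\mathcal D$ be the dense subspace where this transform is in $C_0^\infty(\xi_3>0)^3$. The next lemma follows the methods of Cook and Enss \cite{Enss,DS} and holds for every profile.

\begin{lemm}\label{wave}
The limit $Wv=\lim_{t\to+\infty}e^{\ii tA}(e^{-\ii tA_0}v)|_D$ defines an isometry $W:L^2_+\to L^2(D)^3$ which intertwines $A_0$ and $A$. For $v\in\mathcal D$,
\begin{equation}\label{en}
\mathcal E_D(e^{-\ii tA}Wv-e^{-\ii tA_0}v;t)\to0\quad\text{as }t\to+\infty .
\end{equation}
The projection $Q=1-WW^*$ commutes with $H$. For $\chi\in C_0^\infty(\xi_3>0)$,
\begin{equation}\label{enss}
\|Q\,1_D\,\chi(-\ii\nabla)1_{U_L}\|\to0\quad\text{as }L\to\infty .
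\end{equation}
\end{lemm}

\begin{proof}
Let $v=\chi(-\ii\nabla)1_{U_L}v_0$ with $L\ge2b+2$, and put $w(t)=e^{-\ii tA_0}v$. On $\supp\chi$ both vertical group velocities have a positive lower bound. Integrating by parts in $\xi_3$ for each $\xi$, we obtain
\[
\|w(t)\|_{H^1(x_3<b+1)}+\|\partial_tw(t)\|_{L^2(x_3<b+1)}\le C(L+t)^{-3}\|v_0\|,\qquad t\ge0 .
\]
The same decay in $t$ holds for $v\in\mathcal D$. Let $\zeta(x_3)$ be smooth, equal to $0$ below $b$ and to $1$ above $b+1$. Then $g=(\partial_t^2+H)(\zeta w)$ obeys the same bound in $L^2$. Put
\[
y(t)=\int_t^\infty A^{-1}\sin((t'-t)A)\,g(t')\dd t',\qquad u=\zeta w-y .
\]
Then $\partial_t^2u+Hu=0$ and $\|y(0)\|\le CL^{-1}\|v_0\|$. Moreover, $y(t)\to0$ in $L^2$ and in energy as $t\to+\infty$.

Choose a Schwartz function $\varrho(t)$ such that convolution with $\varrho$ preserves $w$ and annihilates $e^{\ii\omega t}$ for all $\omega\ge0$. The solution $\varrho*u-u=y-\varrho*y$ has constant energy which tends to zero, so it vanishes. Hence $u(t)=e^{-\ii tA}u(0)$. This proves the existence of $Wv=u(0)$, and \eqref{en}. Since $w(t)$ leaves the region $x_3<b+1$, we have $\|Wv\|=\|v\|$, and $W$ extends to $L^2_+$. The intertwining property follows from the definition, and it implies that $Q$ commutes with $H$. Finally, $QWv=0$ and $\|Wv-v|_D\|\le CL^{-1}\|v_0\|$, which gives \eqref{enss}.
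\end{proof}

Our aim is to prove that $Q=0$. The next lemma says that a field which stays bounded in the layer sends no power into the range of $Q$. It makes no reference to a boundary condition.

\begin{lemm}\label{norad}
Let $\theta$ be admissible at $E$, and let $\eps\to0$ along a sequence. Suppose that $u_\eps\in L^2(D)^3$ solves $-\Delta^*u_\eps-(E+\ii\eps)u_\eps=\theta$ in $U_{b-1}$ and is bounded in $L^2(S_b)^3$. Then $\eps\|Qu_\eps\|^2\to0$.
\end{lemm}

\begin{proof}
Fix $L>b+2$. By Lemma \ref{up}, $\eps\|u_\eps\|^2_{L^2(S_L)}\to0$. By the same lemma, the full Fourier transform of $1_{U_L}u_\eps$ is, up to a factor of constant modulus,
\[
\frac{a_{\rm p}(\xi)}{\xi_3-\beta}+\frac{a_{\rm s}(\xi)}{\xi_3-\gamma},
\]
with $a_{\rm p},a_{\rm s}$ bounded in $L^2(\R^2)$ uniformly in $\eps$ and $L$. We have
\[
\eps\int_\R\frac{{\rm d}\xi_3}{|\xi_3-\beta|^2}=\frac{\pi\eps}{\Im\beta}=2\pi c_{\rm p}^2\,\Re\beta,
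\]
and likewise for $\gamma$. In particular $\eps\|1_{U_L}u_\eps\|^2\le C$.

Given $\delta>0$, choose $\chi\in C_0^\infty(\xi_3>0)$ with $0\le\chi\le1$, equal to $1$ for $|\xi|\le\kappa_{\rm s}+1$ and $\delta/2\le\xi_3\le\kappa_{\rm s}+1$. If $\Re\beta\le\delta$, the integral above is at most $C\delta$. If $\Re\beta>\delta$ and $\eps$ is small, the same integral with the weight $(1-\chi)^2$ is at most $C\eps/\delta$. The same holds for $\gamma$. Therefore
\[
\limsup_{\eps\to0}\eps\|Qu_\eps\|^2\le C\delta+C\|Q\,1_D\,\chi(-\ii\nabla)1_{U_L}\|^2 .
\]
Let $L\to\infty$, using \eqref{enss}, and then $\delta\to0$.
\end{proof}

\subsection{Values of beams on the boundary}
For $x\in\Gamma$, let $\mathcal V_x$ be the six-dimensional space of functionals
\[
\ell(u)=\mathbf a\cdot u(x)+\Sigma:\nabla u(x),\qquad\mathbf a\in\C^3,\quad\Sigma=\Sigma^\top\in\C^{3\times3},\quad\Sigma\nu(x)=0 .
\]

\begin{lemm}\label{jets}
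Fix $f$, $I$ and $x\in\Gamma$. For almost every $E\in I$, if $\ell\in\mathcal V_x$ annihilates $R(E+\ii0)\theta_l$ for every $l$, then $\mathbf a=0$ and $\Sigma=0$.
\end{lemm}

\begin{proof}
The functions $\ell(R(z)\theta_l)$ are holomorphic in $\Im z>0$. By \eqref{sch} and the limits of $M(z)$, they have nontangential limits almost everywhere. The assertion is that some $6\times6$ minor formed from them is nonzero. By the Luzin--Privalov theorem it suffices to prove it at one point $z$ with $\Im z>0$.

Let $\ell(R(z)\theta_l)=0$ for all $l$. For $v\in L^2$ vanishing in a fixed ball about $x$, \eqref{sch} and the Combes--Thomas estimate give $|\ell(R(z)v)|\le C\|e^{-c|\cdot|}v\|$, with $|\cdot|$ the horizontal distance from the origin. So $\ell(R(z)v)=(v,w)$, where $w$ is square integrable away from $x$ with the weight $e^{c|\cdot|}$. Taking $v\in(H-z)C_0^\infty(D)^3$ shows that $\Delta^*w+\bar zw=0$ in $D$. By Lemma \ref{detect}(i) and analyticity, $w=0$. By density, $\ell(R(z)v)=0$ for every $v\in(H^1(D)^3)^*$ supported away from $x$.

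Now let $u\in C_0^\infty(\R^3)^3$ satisfy $Tu(x)=0$. Then $u|_D=R(z)v$, where $v$ consists of the volume force $-\Delta^*u-zu$ and the surface force $Tu\in C^\alpha(\Gamma)$. Cut both off in a ball of radius $r$ about $x$. As $r\to0$, the removed parts tend to zero in $L^p$ for all $p<\infty$ and in $C^{\alpha/2}(\Gamma)$, respectively. Hence $\ell(u)=0$ by \eqref{sch}. The value and the tangential derivatives of $u$ at $x$ can be prescribed freely, because the normal derivative can be chosen to make $Tu(x)=0$. So $\mathbf a=0$ and $\Sigma=0$.
\end{proof}

\subsection{Completeness}

\begin{proof}[Proof of Theorem \ref{main}]
Almost surely, $H$ has no singular spectrum and $f\in\mathcal A$. Condition on all variables except $\eta_{n,k}$. The values of $\eta_{n,k}$ for which $f\in\mathcal A$ have full conditional probability, and almost all of them are Lebesgue density points of this set. So, almost surely, for every $\phi_*=\phi_{n,k}$ there are $s_m\to0$, $s_m\ne0$, with
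\begin{equation}\label{typ}
f+s_m\phi_*\in\mathcal A\quad\text{for all }m .
\end{equation}
Fix a realization with all these properties, an interval $I$ and a box $K$. For almost every $E$ the limit
\[
Y(E)=\lim_{\eps\to0}\Im\big(GR(E+\ii\eps)QG^*\big)\ge0
\]
exists in norm, and
\begin{equation}\label{Y}
(Y(E)\sx,\sx)=\lim_{\eps\to0}\eps\|QR(E+\ii\eps)G^*\sx_\eps\|^2\quad\text{whenever }\sx_\eps\to\sx\text{ in }\mathcal X .
\end{equation}
Fix $E\in I$ such that $M(E)$ and $Y=Y(E)$ exist, \eqref{A} holds for $f$ and all profiles in \eqref{typ}, and Lemma \ref{jets} holds at a countable dense set of points of $\Gamma$. Only a null set of energies is excluded.

Step 1. Let $\phi_*$ be supported in the interior of the base of $K$, and write $\theta_l=G^*\sx_l$. For $s=0$ or $s=s_m$, put $u_\eps=R_s(E+\ii\eps)\theta_l$. By \eqref{res},
\[
u_\eps=R(E+\ii\eps)G^*(\sx_l-q_sGu_\eps).
\]
If $m$ is large, a Neumann series shows that $Gu_\eps\to\sy_s=(1+M(E)q_s)^{-1}M(E)\sx_l$. By \eqref{A}, $u_\eps$ is bounded in $L^2(S_b)^3$ along a sequence. The deformation is the identity in $U_{b-1}$, so Lemma \ref{norad} applies. With \eqref{Y} and $Y\ge0$ it gives
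\[
Y(\sx_l-q_s\sy_s)=0 .
\]
Subtract the equation for $s=0$, divide by $s_m$ and let $m\to\infty$. We obtain
\begin{equation}\label{key}
Yq_0'\sy_0=0 .
\end{equation}
The first two components of $\sy_0$ are $u_l=R(E+\ii0)\theta_l$ and its gradient.

Step 2. Let $\sx\in\mathcal X$ and $z=E+\ii\eps$. The first two components of $Y\sx$ are $\psi$ and $\nabla\psi$, where $\psi$ is the limit in $H^1(K)^3$ of $(2\ii)^{-1}(R(z)-R(\bar z))QG^*\sx$. We have
\[
(H-E)(R(z)-R(\bar z))=\ii\eps(R(z)+R(\bar z)),
\]
and $GR(z)QG^*$ and its adjoint are bounded as $\eps\to0$. So $\Delta^*\psi+E\psi=0$ in $K$ and $T\psi=0$ on $\Gamma_K$, the part of $\Gamma$ over the open base of $K$. Pairing \eqref{key} with $\sx$ and using Lemma \ref{had}, we find
\[
\int\phi_*\big(\sigma(\bar\psi):\nabla u_l-E\,\bar\psi\cdot u_l\big)\dd x'=0 .
\]
Since $\phi_*$ is arbitrary, the bracket vanishes on $\Gamma_K$ for every $l$. At a point $x$ it equals $\ell(u_l)$, where $\ell\in\mathcal V_x$ has $\mathbf a=-E\bar\psi(x)$ and $\Sigma=\sigma(\bar\psi)(x)$. Lemma \ref{jets} gives $\psi=0$ at a dense set of points, and so on $\Gamma_K$. The extension of $\psi$ by zero solves the Navier equation across $\Gamma_K$. By analyticity, $\psi=0$ in $K$.

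Step 3. Let $g\in L^2(K)^3$ and $\sx=(g,0,0)$. By Step 2, $(Y(E)\sx,\sx)=0$ for almost every $E\in I$. This number is $\pi$ times the density of the absolutely continuous part of the spectral measure of $Qg$. There is no singular part, and $I$ and $K$ are arbitrary. Hence $Q=0$. Thus $W$ is a unitary equivalence between $H_0$ on $L^2_+$ and $H$, which proves (i).

Since $AW\mathcal D=W\mathcal D$ is dense in $L^2(D)^3$, the solutions
\[
u=e^{-\ii tA}Wv_1+\overline{e^{-\ii tA}Wv_2},\qquad v_1,v_2\in\mathcal D,
\]
are dense in the energy norm. For them, \eqref{en} gives (ii) with $w_+=e^{-\ii tA_0}v_1+\overline{e^{-\ii tA_0}v_2}$, and $w_+$ has the same energy as $u$. The energy of this $w_+$ in any slab tends to zero. Conservation of energy extends these assertions to all $u$. Time reversal gives the case $t\to-\infty$.
\end{proof}

\begin{rema}\label{smooth}
The size of the coefficients in \eqref{model} enters, apart from the $C^{1,\alpha}$ bound, only through Lemma \ref{rough}. Replace $2^{-n(1+\alpha)}$ by any smaller positive numbers, for instance by ones which make the series $C^\infty$. Then Steps 1--3 still show that, almost surely, the range of $W$ is the whole absolutely continuous subspace of $H$. So these smoother surfaces have no absolutely continuous surface channel either.
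\end{rema}

\section{Concluding remarks}\label{sec:7}

We have proved that a traction-free surface with multiscale random roughness, however small, almost surely neither guides nor traps elastic waves. All energy is eventually carried away by body waves. We have also solved the scattering problem for beams at almost every frequency under the UASR alone. The following questions are not answered here.
\begin{itemize}
\item Roughness at all small scales is used to exclude singular spectrum. We do not know whether trapped modes are absent for the smooth surfaces of Remark \ref{smooth}.
\item The argument gives no rate for the decay of the energy in a layer. It would be desirable to derive the attenuation length predicted in \cite{MM}.
\item Theorem \ref{beam} concerns beams and almost every frequency. Its extension to every frequency, and to point sources with solutions in $H^1(S_L)^3$, is open.
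\end{itemize}

\begin{thebibliography}{99}
\bibitem{Arens} T. Arens, Existence of solution in elastic wave scattering by unbounded rough surfaces, Math. Methods Appl. Sci. 25 (2002), 507--528.
\bibitem{AT} R. J. Asaro and W. A. Tiller, Interface morphology development during stress corrosion cracking I, Metall. Trans. 3 (1972), 1789--1796.
\bibitem{Aza} N. Azamov, Absolutely continuous and singular spectral shift functions, Dissertationes Math. 480 (2011).
\bibitem{BS} M. Sh. Birman and M. Z. Solomyak, Remarks on the spectral shift function, J. Soviet Math. 3 (1975), 408--419.
\bibitem{CL} R. Carmona and J. Lacroix, Spectral Theory of Random Schr\"odinger Operators, Birkh\"auser, 1990.
\bibitem{CM} S. N. Chandler-Wilde and P. Monk, Existence, uniqueness, and variational methods for scattering by unbounded rough surfaces, SIAM J. Math. Anal. 37 (2005), 598--618.
\bibitem{CT} J. M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Comm. Math. Phys. 34 (1973), 251--270.
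\bibitem{DS} E. B. Davies and B. Simon, Scattering theory for systems with different spatial asymptotics on the left and right, Comm. Math. Phys. 63 (1978), 277--301.
\bibitem{DG} Y. Dermenjian and J.-C. Guillot, Scattering of elastic waves in a perturbed isotropic half space with a free boundary. The limiting absorption principle, Math. Methods Appl. Sci. 10 (1988), 87--124.
\bibitem{DMN} M. Dur\'an, I. Muga and J.-C. N\'ed\'elec, The outgoing time-harmonic elastic wave in a half-plane with free boundary, SIAM J. Appl. Math. 71 (2011), 443--464.
\bibitem{EH12} J. Elschner and G. Hu, Elastic scattering by unbounded rough surfaces, SIAM J. Math. Anal. 44 (2012), 4101--4127.
\bibitem{EH15} J. Elschner and G. Hu, Elastic scattering by unbounded rough surfaces: solvability in weighted Sobolev spaces, Appl. Anal. 94 (2015), 251--278.
\bibitem{Enss} V. Enss, Asymptotic completeness for quantum mechanical potential scattering I, Comm. Math. Phys. 61 (1978), 285--291.
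\bibitem{HLZ} G. Hu, P. Li and Y. Zhao, Elastic scattering from rough surfaces in three dimensions, J. Differential Equations 269 (2020), 4045--4078.
\bibitem{HWXZ} G. Hu, T. Wang, X. Xu and Y. Zhao, Time-harmonic elastic scattering by unbounded deterministic and random rough surfaces in three dimensions, arXiv:2401.15581.
\bibitem{JL00} V. Jak\v si\'c and Y. Last, Corrugated surfaces and a.c. spectrum, Rev. Math. Phys. 12 (2000), 1465--1503.
\bibitem{JL01} V. Jak\v si\'c and Y. Last, Surface states and spectra, Comm. Math. Phys. 218 (2001), 459--477.
\bibitem{Koo} P. Koosis, Introduction to $H_p$ Spaces, 2nd ed., Cambridge University Press, 1998.
\bibitem{MM} A. A. Maradudin and D. L. Mills, The attenuation of Rayleigh surface waves by surface roughness, Ann. Physics 100 (1976), 262--309.
\bibitem{MBC} L. Margerin, A. Bajaras and M. Campillo, A scalar radiative transfer model including the coupling between surface and body waves, arXiv:1907.05624.
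\bibitem{MP} G. F. Miller and H. Pursey, On the partition of energy between elastic waves in a semi-infinite solid, Proc. Roy. Soc. London A 233 (1955), 55--69.
\bibitem{Mor} C. B. Morrey, Multiple Integrals in the Calculus of Variations, Springer, 1966.
\bibitem{Nab} S. N. Naboko, Nontangential boundary values of operator-valued $R$-functions in a half-plane, Leningrad Math. J. 1 (1990), 1255--1278.
\bibitem{Pie} R. Pierrat, P. Ambichl, S. Gigan, A. Haber, R. Carminati and S. Rotter, Invariance property of wave scattering through disordered media, Proc. Natl. Acad. Sci. USA 111 (2014), 17765--17770.
\bibitem{SW} B. Simon and T. Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, Comm. Pure Appl. Math. 39 (1986), 75--90.
\bibitem{Wat} M. Watanabe, Scattering theory for bulk and surface waves in an impedance half-space, I and II, arXiv:2610.27885 and arXiv:2610.30575.
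\bibitem{Yaf} D. R. Yafaev, Mathematical Scattering Theory: General Theory, Amer. Math. Soc., 1992.
\end{thebibliography}

\end{document}
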